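\documentclass[12pt,a4paper]{amsart}
\usepackage{amsfonts,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{St}[Th]{Statement}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Ex}[Th]{Example}
\newtheorem{Prob}[Th]{Problem}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{An exact Brunn--Minkowski inequality for sumsets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be a finite set in a torsion-free commutative group that cannot be covered by $\exp(d^{1+o(1)})$ cosets of a subgroup of rank less than $d$. We prove that
$$|A+B+V|^{1/d}\geq |A|^{1/d}+|B|^{1/d}$$
for all nonempty finite $A,B$. Previously this was known for cubes and quasicubes. The threshold is optimal up to the $o(1)$. As consequences, we determine the induced tripling of all such subsets of $\Z^d$, and we obtain Ruzsa's discrete Brunn--Minkowski conjecture with a nearly optimal dependence on the dimension. The proof uses the polynomial method.
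\end{abstract}

\maketitle

\section{Introduction}

Which finite sets $V$ force every sum $A+B+V$ to be as large as the Brunn--Minkowski inequality predicts? The model is the observation of Green and Tao \cite{GT} that
\begin{equation}\label{BM}
|A+B+V|^{1/d}\geq |A|^{1/d}+|B|^{1/d}
\end{equation}
for all nonempty finite $A,B\subset\Z^d$ when $V=\{0,1\}^d$. Matolcsi, Ruzsa, Shakan and Zhelezov \cite{MRSZ} (see also \cite{GMRSZ}) extended this to \emph{quasicubes}, which are built recursively by placing two quasicubes of one dimension less in parallel hyperplanes. They introduced the \emph{induced tripling}
$$\beta(V)=\inf_{A,B}\frac{|A+B+V|}{\sqrt{|A||B|}},$$
and conjectured that it is governed by the way $V$ meets affine subspaces, so that no special shape should be needed.

We show that \eqref{BM} holds for every $V$ that cannot be covered by a moderate number of parallel hyperplanes. This includes large sets in general position, on which induction along fibers has nothing to work with.

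In the first part we replace each set by the exponents of its standard monomials. This operation acts like a compression. Pl\"unnecke's inequality then allows us to replace $V$ by an iterated sumset $nV$, provided the standard monomials of $nV$ include a box of side $2^n$. In the second part we find such boxes, using B\'ezout's theorem and a tangent space argument. Different directions may require very different values of $n$, and the main difficulty is to accommodate them all in one monomial order.

\vskip 1cm
\centerline{\large\bf Part I: sumsets}

\section{Main results}

Throughout, $G$ is a torsion-free commutative group, $nV$ is the $n$-fold sumset with $0V=\{0\}$, and logarithms are natural unless a base is shown.

\begin{Def}[Thickness]
For a finite $V\subset G$ and $d\geq1$, let $\tau_d(V)$ be the least $N$ such that $V$ is covered by $N$ cosets of a single subgroup of rank less than $d$.
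\end{Def}

For $V\subset\Z^d$ this is the least number of parallel hyperplanes covering $V$. In general the rank of $G$ is unrelated to $d$. We put
\begin{equation}\label{F}
F(d)=d\exp\left(C_0\sqrt{\log(2d)\log\log(4d)}\right)=d^{1+o(1)},
\end{equation}
where $C_0$ is a sufficiently large absolute constant.

\begin{Th}[Brunn--Minkowski for thick sets]\label{main}
Let $d,k\geq 1$ and $b\geq\max(k,2)$ be integers, and let $V\subset G$ be finite with $\tau_d(V)>b^{F(d)}$. For all nonempty finite $A_1,\dots,A_k\subset G$ we have
$$|A_1+\dots+A_k+V|^{1/d}\geq |A_1|^{1/d}+\dots+|A_k|^{1/d}+b-k.$$
In particular \eqref{BM} holds whenever $\tau_d(V)>2^{F(d)}$.
\end{Th}

The right side is what one gets from $V=\{0,\dots,b-1\}^d$ when the $A_i$ are cubes. The case $k=1$ is an isoperimetric inequality valid for sets of every size.

\begin{Ex}[The threshold]\label{ex}
Let $V=\{(j,j^2,\dots,j^d):1\leq j<b^d\}$. A hyperplane contains at most $d$ of these points, so $\tau_d(V)\geq(b^d-1)/d$. The conclusion of Theorem~\ref{main} fails when every $A_i$ is a singleton. Thus $F(d)$ cannot be replaced by $(1-\eps)d$.
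\end{Ex}

Earlier discrete Brunn--Minkowski inequalities fall into three kinds. Some require a cube or a quasicube \cite{GT,MRSZ,BIKM}. Some assume only full dimension, and have a much smaller right side \cite{GG}. The others assume thickness and carry an error term: these include the Freiman--Bilu theorem \cite{Bilu,GT}, the theorem of van Hintum, Keevash and Tiba \cite{HKT} discussed below, and its functional form \cite{vH}. To our knowledge, \eqref{BM} was not known to follow from any lower bound on $\tau_d(V)$, however large.

Following \cite{MRSZ}, let $\beta'$ and $\beta''$ be defined like $\beta$ with the restrictions $|A|=|B|$ and $A=B$ respectively. For conjugate exponents $1<p,q<\infty$, let $\beta_p$ be defined with the denominator $|A|^{1/p}|B|^{1/q}$.

\begin{Cor}[Thick sets have maximal tripling]\label{tripling}
If $V\subset\Z^d$ is finite and $\tau_d(V)>2^{F(d)}$, then
$$\beta(V)=\beta'(V)=\beta''(V)=2^d,\qquad \beta_p(V)=\bigl(p^{1/p}q^{1/q}\bigr)^d.$$
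\end{Cor}

\begin{proof}
The lower bounds follow from \eqref{BM} and $x+y\geq(px)^{1/p}(qy)^{1/q}$. For the upper bounds take large cubes with sides in the ratio $1/p:1/q$.
\end{proof}

The log-span conjecture of \cite{MRSZ} asserts that $\beta(V)=|V|$ if every $j$-dimensional subset of $V$ has at most $2^j$ elements. It predicts $\beta(V)=2^d$ for a set in general position in $\Z^d$ as soon as $|V|\geq2^d$. Corollary~\ref{tripling} gives this value as soon as $|V|>d\,2^{F(d)}=2^{d^{1+o(1)}}$. We do not prove the log-span conjecture itself.

Read in the other direction, Theorem~\ref{main} describes the sets with small tripling.

\begin{Cor}[Inverse theorem for $\beta$]\label{inverse}
Let $V\subset G$ be finite and nonempty, and suppose $\beta(V)\leq K$. (This holds, for instance, if $|V+V+V|\leq K|V|$.) Then $V$ is covered by
$$2^{F(\lfloor\log_2K\rfloor+1)}=\exp\bigl((\log K)^{1+o(1)}\bigr)$$
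cosets of a subgroup of rank at most $\log_2K$.
\end{Cor}

\begin{proof}
With $d=\lfloor\log_2K\rfloor+1$ we have $\beta(V)<2^d$, so \eqref{BM} fails for some $A,B$.
\end{proof}

The bound on the rank is exact, as a large cube in $\Z^s$ has $\beta=2^s$. The closest known result is the weak polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners and Tao \cite{GGMT,GMT}. It gives the better count $K^{O(1)}$ of cosets, but with rank $C\log K$ for a large constant $C$. Our proof is independent of that theorem and of Freiman's theorem, and it does not use entropy.

Finally, the third summand can be dropped at a small price.

\begin{Cor}[Two summands]\label{two}
Let $0<\eps<1$ and $b=\lceil(80/\eps^5)^{16/\eps^3}\rceil$. If $A,B\subset G$ are finite and nonempty and $\tau_d(B)>b^{F(d)}$, then
$$|A+B|^{1/d}\geq|A|^{1/d}+(1-\eps)|B|^{1/d}.$$
\end{Cor}

The existence of some threshold depending on $d$ and $\eps$ was conjectured by Ruzsa \cite[Conjecture 4.12]{RuzsaICM} and is due to van Hintum, Keevash and Tiba \cite{HKT}. For fixed $d$, and $|A|/|B|$ bounded below, they obtain the optimal dependence on $\eps$, which we do not. Their dependence on $d$ comes from Freiman's theorem and is not made explicit. For fixed $\eps$ our threshold is $\exp(d^{1+o(1)})$. It cannot be subexponential: take a singleton $A$, and a set $B$ in general position with $\lceil\eps^{-d}\rceil-1$ points.

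\begin{Prob}
Does Theorem~\ref{main} hold with $F(d)=O(d)$?
\end{Prob}

All these results come from Theorem~\ref{core} below, which compares $V$ with a cube.

\section{Pl\"unnecke's inequality in layers}

Pl\"unnecke's inequality controls $X+nV$ for one subset $X$ of a given set. To avoid any loss we have to account for the whole set. The next lemma is a form of the arguments of Petridis \cite{Pet12,Pet13}, and we include the proof.

\begin{Lemma}[Layers]\label{layers}
Let $S,V\subset G$ be finite and nonempty. There are sets $\emptyset=X_0\subsetneq X_1\subsetneq\dots\subsetneq X_L=S$ and numbers $1\leq\kappa_1\leq\dots\leq\kappa_L$ such that, writing $c_l=|X_l\setminus X_{l-1}|$,
$$|S+V|=\sum_{l\leq L}\kappa_lc_l,\qquad |X_i+nV|\leq\sum_{l\leq i}\kappa_l^nc_l$$
for all $1\leq i\leq L$ and $n\geq1$.
\end{Lemma}

\begin{proof}
Given $J=X_{l-1}\neq S$, choose $X=X_l$ with $J\subsetneq X\subset S$ to minimize
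$$\frac{|X+V|-|J+V|}{|X|-|J|},$$
and call the minimum $\kappa=\kappa_l$. Clearly $\kappa_1\geq1$. Since $X_{l+1}$ was a candidate at step $l$, we have $\kappa_{l+1}\geq\kappa_l$. The formula for $|S+V|$ telescopes. By minimality,
\begin{equation}\label{marg}
|X+V|-|X'+V|\leq\kappa(|X|-|X'|)\qquad(J\subset X'\subset X).
\end{equation}

We claim that for any finite set $R=\{r_1,\dots,r_m\}$,
\begin{equation}\label{rel}
|X+R+V|-|J+R+V|\leq\kappa\bigl(|X+R|-|J+R|\bigr).
\end{equation}
Put $Y_i=(J+R)\cup(X+\{r_1,\dots,r_i\})$ and $X_i'=\{x\in X:x+r_i\in Y_{i-1}\}$. Then $J\subset X_i'$ and $|Y_i|-|Y_{i-1}|=|X|-|X_i'|$. Since $X_i'+V+r_i\subset Y_{i-1}+V$, inequality \eqref{marg} gives
$$|Y_i+V|-|Y_{i-1}+V|\leq|X+V|-|X_i'+V|\leq\kappa(|Y_i|-|Y_{i-1}|).$$
Summing over $i$ proves \eqref{rel}. Taking $R=(n-1)V$ and inducting on $n$, we obtain $|X_l+nV|-|X_{l-1}+nV|\leq\kappa_l^nc_l$. It remains to sum over $l\leq i$.
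\end{proof}

Since $\kappa_1\leq|S+V|/|S|$, the case $i=1$ is the usual inequality of Pl\"unnecke:
\begin{equation}\label{Plu}
|X_1+nV|\leq\bigl(|S+V|/|S|\bigr)^n|X_1|.
\end{equation}

\section{Staircases}

We first move to a complex vector space of dimension exactly $d$. For a linear subspace $W$, we write $S/W$ for the image of a set $S$ in the quotient by $W$.

\begin{St}[Generic embedding]\label{embed}
If $G$ is finitely generated, there is an injective homomorphism $\varphi:G\to\C^d$ such that $|\varphi(V)/W|\geq\tau_d(V)$ for every finite $V\subset G$ and every proper subspace $W\subset\C^d$.
\end{St}

\begin{proof}
Identify $G$ with $\Z^s$, and let $\varphi$ be given by a $d\times s$ matrix whose entries are algebraically independent over $\Q$. It is injective. If $g_1,\dots,g_d\in G$ are independent, then $\det(\varphi(g_1),\dots,\varphi(g_d))$ is a nonzero integer polynomial in the entries, so it does not vanish. Hence $\varphi^{-1}(W)$ has rank less than $d$.
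\end{proof}

Let $\N=\{0,1,\dots\}$. Fix linear coordinates $x_1,\dots,x_d$ on $\C^d$ and a \emph{monomial order}, that is, a well-ordering $\prec$ of $\N^d$ compatible with addition.

\begin{Def}[Staircase]
For a finite $S\subset\C^d$, let $\Delta(S)$ be the set of $\alpha\in\N^d$ such that no polynomial with leading monomial $x^\alpha$ vanishes on $S$. For $\alpha\in\N^d$, let $z(\alpha)$ be the number of $i$ with $\alpha_i=0$.
\end{Def}

The monomials $x^\alpha$ with $\alpha\in\Delta(S)$ are the standard monomials of $S$. They form a basis of the functions on $S$, so $|\Delta(S)|=|S|$. The set $\Delta(S)$ is a down-set, and $S\subset S'$ implies $\Delta(S)\subset\Delta(S')$.

The following fact is the multiplicativity of a valuation, familiar from the theory of Newton--Okounkov bodies \cite{KK}. See Gundlach \cite{Gun} for the use of staircases on lattice points in convex sets.

\begin{Lemma}[Staircases shrink sumsets]\label{stair}
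$\Delta(S)+\Delta(S')\subset\Delta(S+S')$.
\end{Lemma}

\begin{proof}
For a function $c$ on $S$ put $m_c(\gamma)=\sum_{s\in S}c(s)s^\gamma$. By duality, $\alpha\in\Delta(S)$ if and only if there is a $c$ with $m_c(\alpha)\neq0$ and $m_c(\gamma)=0$ for all $\gamma\prec\alpha$. Take such functions $c,c'$ for $\alpha\in\Delta(S)$ and $\alpha'\in\Delta(S')$. Their convolution is supported on $S+S'$, and
$$m_{c*c'}(\gamma)=\sum_{\delta+\delta'=\gamma}\binom{\gamma}{\delta}m_c(\delta)m_{c'}(\delta').$$
A nonzero term requires $\delta\succeq\alpha$ and $\delta'\succeq\alpha'$. So there is none if $\gamma\prec\alpha+\alpha'$, and exactly one if $\gamma=\alpha+\alpha'$.
\end{proof}

We need two facts about adding a box. The second is the argument of Green and Tao for \eqref{BM}.

\begin{St}[Adding a box]\label{box}
\begin{enumerate}
\item[(i)] If $E\subset\N^d$ is a finite down-set and $P=\prod_i\{0,\dots,m_i-1\}$, then
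$$|E+P|=\sum_{\alpha\in E}\ \prod_{i:\,\alpha_i=0}m_i.$$
\item[(ii)] If $E_1,\dots,E_k\subset\Z^d$ are finite and nonempty and $b\geq k$, then
$$|E_1+\dots+E_k+\{0,\dots,b-1\}^d|^{1/d}\geq\sum_i|E_i|^{1/d}+b-k.$$
\end{enumerate}
\end{St}

\begin{proof}
(i) Send $\gamma\in\N^d$ to the vector $\alpha$ with $\alpha_i=\max(\gamma_i-m_i+1,0)$. As $E$ is a down-set, $\gamma\in E+P$ if and only if $\alpha\in E$. Now count the preimages of each $\alpha$.

(ii) The cardinality on the left is the volume of $\sum_i(E_i+[0,1]^d)+[0,b-k]^d$. Apply the Brunn--Minkowski inequality.
\end{proof}

We can now state the core estimate, which is proved in Section~\ref{last}.

\begin{Th}[Comparison with a cube]\label{core}
Let $b\geq2$ be an integer, and let $V\subset\C^d$ be finite with $|V/W|>b^{F(d)}$ for every proper subspace $W$. There are linear coordinates and a monomial order such that every finite $S\subset\C^d$ satisfies
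$$|S+V|\geq\sum_{\alpha\in\Delta(S)}b^{z(\alpha)}=|\Delta(S)+\{0,\dots,b-1\}^d|.$$
\end{Th}

\begin{proof}[Proof of Theorem~\ref{main}]
Apply Statement~\ref{embed} to the group generated by all the sets involved, so that they lie in $\C^d$. Use Theorem~\ref{core} with $S=A_1+\dots+A_k$. By Lemma~\ref{stair},
$$|S+V|\geq|\Delta(A_1)+\dots+\Delta(A_k)+\{0,\dots,b-1\}^d|,$$
and Statement~\ref{box}(ii) finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{two}]
Put $x=(|B|/|A|)^{1/d}$. If $x\geq1/\eps$, the claim follows from $|A+B|\geq|B|$.

Suppose $x\leq\eps^2/2$. As in \cite{Ruzsa95,HKT}, we pass to an iterated sumset. Let $n=\lceil2/\eps\rceil\leq b$, and take $X\subset A$ from \eqref{Plu} with $S=A$ and $V=B$. Apply Theorem~\ref{main} with $V=B$ to the summands $X$ and $n-1$ copies of $B$. This gives
$$\bigl(|A+B|/|A|\bigr)^{n/d}\geq\bigl(|X+nB|/|X|\bigr)^{1/d}\geq1+y,\qquad y=(n-1)x\leq\eps.$$
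The claim follows, since
$$(1+y)^{1/n}\geq1+\frac yn\Bigl(1-\frac y2\Bigr)\geq1+(1-\eps/2)^2x\geq1+(1-\eps)x.$$

Now let $\eps^2/2<x<1/\eps$. We may assume $|A+B|\leq(1+x)^d|A|$. Then \eqref{Plu} with $n=2$ gives
$$|B+B|\leq(1+x)^{2d}|A|=(x+2+1/x)^d|B|\leq(5/\eps^2)^d|B|.$$
Pass to $\C^d$ and apply Theorem~\ref{core} with $S=V=B$. Put $\eta=\eps^3/16$, so that $b^\eta\geq5/(\eps^2\eta)$. It follows that at most $\eta|B|$ elements $\alpha\in\Delta(B)$ have $z(\alpha)>\eta d$.

There are at most $(e/\eta)^{\eta d}$ sets $I\subset\{1,\dots,d\}$ with $|I|\leq\eta d$. So for one of them, at least $(1-\eta)(\eta/e)^{\eta d}|B|$ elements of $\Delta(B)$ vanish exactly on $I$. Subtract $1$ from each of their nonzero coordinates and call the resulting set $E$. The sum of $E$ and the discrete unit cube in the coordinates outside $I$ lies in $\Delta(B)$. Hence
$$|A+B|\geq|\Delta(A)+\Delta(B)|\geq2^{-\eta d}|\Delta(A)+E+\{0,1\}^d|.$$
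By Statement~\ref{box}(ii),
\begin{align*}
|A+B|^{1/d}&\geq(1-\eta)\Bigl(|A|^{1/d}+(1-\eta)(\eta/e)^\eta|B|^{1/d}\Bigr)\\
&\geq|A|^{1/d}+\Bigl(1-\frac\eta x-2\eta-\eta\log\frac e\eta\Bigr)|B|^{1/d}.
\end{align*}
Here $\eta/x\leq\eps/8$, $2\eta\leq\eps/8$ and $\eta\log(e/\eta)\leq2\sqrt\eta\leq\eps/2$.
\end{proof}

\vskip 1cm
\centerline{\large\bf Part II: polynomials}

\section{Hulls}

From now on $d$ is fixed, $\ell=1+\log d$, and $Q$ is a complex vector space of dimension at most $d$. The sets $S,S',U\subset Q$ are finite and nonempty.

\begin{Def}[Hull and Hilbert function]
For real $t\geq0$, the \emph{hull} $Z_t(S)$ is the common zero set of the polynomials of degree at most $t$ that vanish on $S$. We write $h_S(t)$ for the dimension of the space of restrictions to $S$ of polynomials of degree at most $t$. We say that $S$ \emph{fills} a subspace $W$ \emph{in degree} $t$ if $Z_t(S)$ contains a translate of $W$.
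\end{Def}

The hull is the finite degree Zariski closure of Nie and Wang \cite{NW}. Both $h_S(t)$ and the property of filling are unchanged by translating $S$. Filling persists when $S$ is enlarged or $t$ is decreased.

\begin{St}[Basic properties]\label{basic}
\begin{enumerate}
\item[(i)] $Z_t(S)+Z_t(S')\subset Z_t(S+S')$.
\item[(ii)] $h_{S+S'}(t)\leq h_S(t)h_{S'}(t)$, and $h_{S/W}(t)\leq h_S(t)$.
\item[(iii)] For an integer $T\geq0$, $\min(|S|,T+1)\leq h_S(T)\leq(T+1)^{\dim Q}$.
\end{enumerate}
\end{St}

\begin{proof}
The polynomial $P(x+y)$ has degree at most $\deg P$ in each of $x$ and $y$. If $\deg P\leq t$ and it vanishes on $S\times S'$, then it vanishes on $Z_t(S)\times S'$, and hence on $Z_t(S)\times Z_t(S')$. This gives (i). Expanding it as a sum of products gives the first part of (ii), and pulling back polynomials gives the second. For (iii), any $T+1$ points can be interpolated using products of $T$ affine functions, and the upper bound counts monomials.
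\end{proof}

\begin{Lemma}[Extension]\label{ext}
Suppose $S$ fills a subspace $W$ of dimension $w$ in degree $t$.
\begin{enumerate}
\item[(i)] If $W'\supset W$ and $S'/W$ fills $W'/W$ in degree $t$, then $S+S'$ fills $W'$ in degree $t$.
\item[(ii)] If $a,s\geq0$ are integers with $s+aw\leq t$, then
$$h_{S+S'}(s+aw)\geq(a+1)^wh_{S'/W}(s).$$
\end{enumerate}
\end{Lemma}

\begin{proof}
Translate $S$ so that $W\subset Z_t(S)$, and choose coordinates $(u,y)$ on $Q\cong W\times Q/W$. Let $P=\sum_\gamma u^\gamma P_\gamma(y)$ have degree at most $t$ and vanish on $S+S'$. By Statement~\ref{basic}(i) it vanishes on $W+S'$, so every $P_\gamma$ vanishes on $S'/W$. Therefore $P$ vanishes on $W\times Z_t(S'/W)$, which proves (i).

For (ii), take $h_{S'/W}(s)$ polynomials $R_j(y)$ of degree at most $s$ that are independent on $S'/W$. By what we have just seen, the products $u^\gamma R_j(y)$ with $\gamma\in\{0,\dots,a\}^w$ are independent on $S+S'$.
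\end{proof}

\section{Filling a subspace}

We now show that a large set has a multiple that fills a subspace. Results of this type go back to the zero estimates of transcendence theory, notably that of Philippon \cite{Phi}, where the number of summands equals the dimension. Here the number of summands must be at most the logarithm of the degree, up to small factors.

We use two standard facts about an irreducible affine variety $Y$ of dimension $m$.
\begin{itemize}
\item B\'ezout's inequality: if $m\geq1$ and $P$ does not vanish identically on $Y$, then all components of $Y\cap\{P=0\}$ have dimension $m-1$, and their degrees add up to at most $\deg P\cdot\deg Y$.
\item Chardin's bound \cite{Cha}: for an integer $T\geq1$, the restrictions to $Y$ of the polynomials of degree at most $T$ span a space of dimension at most $\deg Y\binom{T+m}{m}\leq\deg Y\,(T+1)^m$.
\end{itemize}

\begin{Lemma}[A variety in the hull]\label{variety}
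Let $T\geq1$ be an integer, let $\lambda>0$, and put $t_m=\exp(\lambda/(2\ell m))$. If $h_U(T)>e^\lambda$, then for some $1\leq m\leq\dim Q$ with $t_m<T+1$, the hull $Z_{t_m}(U)$ contains an irreducible variety of dimension $m$.
\end{Lemma}

\begin{proof}
Let $m_0=\lfloor\lambda/(2\log(T+1))\rfloor$, so that $(T+1)^{m_0}\leq e^{\lambda/2}$. By Statement~\ref{basic}(iii) we have $m_0<\dim Q$. For $m>m_0$ we have $t_m<T+1$.

Suppose the conclusion fails for every $m_0<m\leq\dim Q$. Then for each irreducible $Y$ of such a dimension $m$, some polynomial of degree at most $t_m$ vanishes on $U$ but not on $Y$. Start from $Y=Q$ and cut each component in turn. By B\'ezout's inequality, $U$ is covered by irreducible varieties of dimension $m_0$ and total degree at most
$$t_1t_2\cdots t_d\leq e^{\lambda/2},$$
where we used $\sum_{m\leq d}1/m\leq\ell$. Chardin's bound gives $h_U(T)\leq e^{\lambda/2}(T+1)^{m_0}\leq e^\lambda$, a contradiction.
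\end{proof}

Next we add up tangent spaces, as in Terracini's lemma on secant varieties.

\begin{Lemma}[Sums of a variety]\label{tangent}
Let $Y\subset Q$ be an irreducible variety of dimension $m\geq1$. There are a subspace $W$ of dimension $w\geq1$ and an integer $1\leq n\leq6\ell^2w/m$ such that the Zariski closure of $nY$ contains a translate of $W$.
\end{Lemma}

\begin{proof}
For a subspace $E$, let $a(E)$ be the minimum of $\dim(T_yY\cap E)$ over the smooth points $y$ of $Y$. The minimum is attained on a dense Zariski open set $Y_E$. Choose $W\neq0$ to maximize $a(W)/(\dim W)^{1/\ell}$, and write $w=\dim W$ and $a=a(W)$. Comparing with $Q$ gives $a\geq md^{-1/\ell}\geq m/3$. If $E\subset W$ has codimension $c\geq1$ in $W$, then
$$a(E)\leq a\Bigl(1-\frac cw\Bigr)^{1/\ell}\leq a-\frac{ac}{\ell w}.$$
For $y\in Y_W\cap Y_E$, the space $E+(T_yY\cap W)$ has dimension $\dim E+a-a(E)$. So its codimension in $W$ is at most $c\,(1-a/(\ell w))$.

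Start from $E=0$ and repeat this step $n=\lceil\ell^2w/a\rceil\leq6\ell^2w/m$ times. The codimension becomes at most $we^{-\ell}<1$. We obtain $y_1,\dots,y_n\in Y_W$ with
\begin{equation}\label{span}
\sum_{i=1}^n(T_{y_i}Y\cap W)=W.
\end{equation}
The projection $Y_W\to Q/W$ has constant rank. Hence near $y_i$ the fiber $Y\cap(y_i+W)$ is a complex manifold with tangent space $T_{y_i}Y\cap W$. By \eqref{span}, addition on the product of these fibers is a submersion into $y_1+\dots+y_n+W$ at $(y_1,\dots,y_n)$. Thus $nY$ contains a nonempty open subset of this affine space, and such a subset is Zariski dense in it.
\end{proof}

Iterating the two lemmas, we fill a subspace modulo which $U$ is small. The number of summands is controlled by the growth of $U$. Put
$$M=200\ell^4.$$

\begin{Th}[Slow growth gives a filled subspace]\label{stage}
Let $T,\rho\geq1$ be integers and let $\lambda\geq4d\ell^2$. If $h_{\rho U}(T)\leq\exp(\rho\lambda/M)$, then there is a subspace $W$ such that
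$$h_{U/W}(T)\leq e^\lambda,\qquad\text{and $\rho U$ fills $W$ in degree }\exp\Bigl(\frac{\lambda}{2\ell d}\Bigr).$$
\end{Th}

\begin{proof}
Let $t_m$ be as in Lemma~\ref{variety}, and put $W_0=0$. As long as $h_{U/W_{i-1}}(T)>e^\lambda$, apply Lemma~\ref{variety} to $U/W_{i-1}$, and then Lemma~\ref{tangent} to the variety found. Hulls are Zariski closed, so by Statement~\ref{basic}(i) we get a subspace $W_i\supsetneq W_{i-1}$ and integers $m_i,n_i\geq1$ with the following properties. The set $n_iU/W_{i-1}$ fills $W_i/W_{i-1}$ in degree $t_{m_i}$, and with $w_i=\dim(W_i/W_{i-1})$,
$$m_i\leq d,\qquad t_{m_i}<T+1,\qquad n_i\leq6\ell^2w_i/m_i.$$
The process stops at some $W=W_I$ with $h_{U/W}(T)\leq e^\lambda$. Put $n=\sum n_i$. By Lemma~\ref{ext}(i), $nU$ fills $W$ in degree $t_d$. It remains to show that $n\leq\rho$.

Suppose $n>\rho$. The $m_i$ fall into at most $2\ell$ dyadic intervals. So for some $\mu$, the set $J=\{i:\mu\leq m_i<2\mu\}$ satisfies $\sum_{i\in J}n_i\geq n/(2\ell)$, and hence
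$$\sum_{i\in J}w_i\geq\frac{n\mu}{12\ell^3}.$$
Let $s=\min_{i\in J}t_{m_i}$ and $a=\lfloor s/d\rfloor$. Since $s\geq t_d\geq e^{2\ell}\geq d^2$, we have
$$a+1\geq\sqrt s\geq\exp\Bigl(\frac{\lambda}{8\ell\mu}\Bigr).$$

Let $N_i$ and $D_i$ be the sums of the $n_j$ and of the $w_j$ over $j\in J$ with $j\geq i$. Note that $aD_i\leq s$. We claim that
$$h_{N_iU/W_{i-1}}(aD_i)\geq(a+1)^{D_i}\qquad(1\leq i\leq I+1).$$
This is trivial for $i=I+1$. The step from $i+1$ to $i$ is Lemma~\ref{ext}(ii) if $i\in J$, and the second part of Statement~\ref{basic}(ii) if $i\notin J$.

The integer $aD_1$ is less than $T+1$, and $nU$ contains a translate of $N_1U$. So the case $i=1$ gives
$$\log h_{nU}(T)\geq\frac{n\mu}{12\ell^3}\cdot\frac{\lambda}{8\ell\mu}=\frac{n\lambda}{96\ell^4}.$$
On the other hand, Statement~\ref{basic}(ii) and the hypothesis give
$$\log h_{nU}(T)\leq\Bigl\lceil\frac n\rho\Bigr\rceil\frac{\rho\lambda}M\leq\frac{2n\lambda}{M}=\frac{n\lambda}{100\ell^4}.$$
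This is a contradiction.
\end{proof}

\section{Flags}

A large cube fills the space with one summand, while points on the moment curve need $d$ summands but then reach a much higher degree. A general set can behave in different ways in different directions. We sort these directions into a flag, treating the highest degrees first. The conclusion of Theorem~\ref{stage} at one scale will be its hypothesis at the next.

Put
$$r=\Bigl\lceil\sqrt{\ell/\log(2\ell)}\Bigr\rceil,\qquad\rho=\bigl\lceil M(2d)^{1/r}\bigr\rceil.$$

\begin{Th}[Zero estimate along a flag]\label{flag}
Let $b\geq2$, and let $V\subset\C^d$ be finite and nonempty. There are subspaces $0=W_r\subset W_{r-1}\subset\dots\subset W_0$ such that $|V/W_0|\leq b^{F(d)}$ and, for each $0\leq j<r$,
$$\rho^{j+1}V/W_{j+1}\ \text{ fills }\ W_j/W_{j+1}\ \text{ in degree }\ b^{4r\rho^{j+1}}.$$
\end{Th}

\begin{proof}
Define
$$\lambda_0=8d\ell r\rho M^{r-1}\log b,\qquad\lambda_j=\lambda_0(\rho/M)^j,\qquad T=\lfloor e^{\lambda_0}\rfloor.$$
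All $\lambda_j$ are at least $4d\ell^2$. We construct the $W_j$ by downward induction so that
\begin{equation}\label{inv}
h_{\rho^jV/W_j}(T)\leq e^{\lambda_j}.
\end{equation}
For $j=r$ and $W_r=0$ this holds by Statement~\ref{basic}(iii), because
$$d\log(T+1)\leq2d\lambda_0\leq\lambda_r.$$

Given $W_{j+1}$, apply Theorem~\ref{stage} with $U=\rho^jV/W_{j+1}$ and $\lambda=\lambda_j$. Its hypothesis is \eqref{inv} for $j+1$, since $\lambda_{j+1}=\rho\lambda_j/M$. We obtain $W_j\supset W_{j+1}$ satisfying \eqref{inv}, such that $\rho^{j+1}V/W_{j+1}$ fills $W_j/W_{j+1}$ in degree
$$\exp\Bigl(\frac{\lambda_j}{2\ell d}\Bigr)=b^{4r\rho^{j+1}M^{r-1-j}}\geq b^{4r\rho^{j+1}}.$$

At the end we have $h_{V/W_0}(T)\leq e^{\lambda_0}<T+1$. By Statement~\ref{basic}(iii) this forces $|V/W_0|\leq e^{\lambda_0}$. Finally,
$$\frac{\lambda_0}{\log b}\leq16\,d\ell r\,M^r(2d)^{1/r}\leq d\exp\Bigl(O\bigl(\sqrt{\ell\log(2\ell)}\bigr)\Bigr),$$
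which is at most $F(d)$ if $C_0$ in \eqref{F} is large enough.
\end{proof}

\section{Comparison with a cube}\label{last}

In this section we prove Theorem~\ref{core}. Take the flag given by Theorem~\ref{flag}. The hypothesis on $V$ forces $W_0=\C^d$. Choose linear coordinates and a partition of $\{1,\dots,d\}$ into blocks $I_0,\dots,I_{r-1}$, some possibly empty, such that
$$W_j=\{x:\ x_i=0\text{ for all }i\in I_0\cup\dots\cup I_{j-1}\}.$$
Put
$$n_j=\rho^{j+1},\qquad b_j=b^{rn_j},\qquad\omega_0=1,\qquad\omega_{j+1}=d\,b_j\,\omega_j.$$
Since $d\leq b^\rho\leq b_j$ and $\rho\geq2$, we have
\begin{equation}\label{omega}
\omega_{j+1}\leq(b_0b_1\cdots b_j)^2\leq b^{4rn_j}.
\end{equation}
Give weight $\omega_j$ to the variables in $I_j$. Order monomials by total weight, breaking ties lexicographically. This is the monomial order in Theorem~\ref{core}.

\begin{Lemma}[Boxes in the staircases]\label{boxes}
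For each $0\leq j<r$, the staircase $\Delta(n_jV)$ contains the box
$$P_j=\{\alpha\in\N^d:\ \alpha_i<b_j\text{ for }i\in I_j,\ \ \alpha_i=0\text{ for }i\notin I_j\}.$$
\end{Lemma}

\begin{proof}
Suppose a polynomial $P$ vanishes on $n_jV$ and has leading monomial $x^\alpha$ with $\alpha\in P_j$. Every monomial of $P$ has weight at most $d(b_j-1)\omega_j<\omega_{j+1}$. So $P$ involves only the variables in $I_0\cup\dots\cup I_j$, and it has degree less than $\omega_{j+1}$.

Thus $P$ is a polynomial on $\C^d/W_{j+1}$ vanishing on $n_jV/W_{j+1}$. By \eqref{omega} and Theorem~\ref{flag}, it vanishes on a translate of $W_j/W_{j+1}$. In other words, $P$ becomes the zero polynomial when the variables in $I_0\cup\dots\cup I_{j-1}$ are given suitable constant values. But no proper multiple of $x^\alpha$ occurs in $P$, as it would have larger weight. So this substitution leaves the coefficient of $x^\alpha$ unchanged, a contradiction.
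\end{proof}

\begin{proof}[Proof of Theorem~\ref{core}]
Let $S\subset\C^d$ be finite and nonempty, and take $X_l,\kappa_l,c_l$ from Lemma~\ref{layers}. The staircases $\Delta(X_l)$ increase with $l$. Hence the sets $E_l=\Delta(X_l)\setminus\Delta(X_{l-1})$ partition $\Delta(S)$, and $|E_l|=c_l$.

Let $z_j(\alpha)$ be the number of $i\in I_j$ with $\alpha_i=0$. Fix $j$, and write $n=n_j$ and $u_\alpha=b^{rz_j(\alpha)}$. By Statement~\ref{box}(i) and Lemmas~\ref{boxes}, \ref{stair} and \ref{layers}, for every $i\leq L$,
$$\sum_{\alpha\in\Delta(X_i)}u_\alpha^n=|\Delta(X_i)+P_j|\leq|X_i+nV|\leq\sum_{l\leq i}\kappa_l^nc_l.$$
So the numbers $\delta_l=\sum_{\alpha\in E_l}(u_\alpha^n-\kappa_l^n)$ have nonpositive partial sums. By convexity, $u^n-\kappa^n\geq n\kappa^{n-1}(u-\kappa)$ for $u,\kappa>0$. Therefore
$$\sum_{l\leq L}\sum_{\alpha\in E_l}(u_\alpha-\kappa_l)\leq\sum_{l\leq L}\frac{\delta_l}{n\kappa_l^{n-1}}\leq0.$$
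The last step is summation by parts, the weights $1/(n\kappa_l^{n-1})$ being positive and nonincreasing. Since $\sum_l\kappa_lc_l=|S+V|$, we have shown that
$$\sum_{\alpha\in\Delta(S)}b^{rz_j(\alpha)}\leq|S+V|\qquad(0\leq j<r).$$
As $z=z_0+\dots+z_{r-1}$, the inequality of arithmetic and geometric means gives
$$\sum_{\alpha\in\Delta(S)}b^{z(\alpha)}\leq\frac1r\sum_{j=0}^{r-1}\sum_{\alpha\in\Delta(S)}b^{rz_j(\alpha)}\leq|S+V|.$$
The equality in the statement of the theorem is Statement~\ref{box}(i).
\end{proof}

\end{document}
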